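\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{THEOREM}{Theorem}
\renewcommand{\theTHEOREM}{\Alph{THEOREM}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frt}{\mathfrak{t}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Every monodromy is realized without apparent singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a non-empty finite subset of a compact Riemann surface $X$. We prove that every $n$-dimensional representation of $\pi_1(X-S)$ is the monodromy of a scalar differential equation with meromorphic coefficients and no singular points outside $S$. The equation is Fuchsian at all points of $S$ but one. At that point, its poles are bounded in terms of $n$, $|S|$, and the genus. The same holds for opers with any connected reductive structure group.
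\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Let $X$ be a compact connected Riemann surface of genus $g$, with canonical bundle $K$. Fix a point $p\in X$ and a set $R\subset X-p$ of $r\ge0$ further points, and put $S=R\cup\{p\}$.

By an \emph{equation of order $n$ on $X-S$} we mean a differential operator $\mathcal O\to K^n$ on $X-S$ with symbol $1$ that is meromorphic along $S$. In a local coordinate, it reads
\[y^{(n)}+a_1y^{(n-1)}+\dots+a_ny=0,\]
where the $a_i$ have no poles outside $S$. We say that the equation has \emph{level at most $m$} at a point if each $a_i$ has a pole of order at most $im$ there. It is \emph{Fuchsian} at the point if its level is at most $1$.

The Riemann--Hilbert problem for a single equation asks which representations of $\pi_1(X-S)$ arise as monodromy. Fuchsian equations depend on too few parameters to give all of them. The classical solutions therefore enlarge $S$ by \emph{apparent singularities}: extra poles of the coefficients around which the monodromy is trivial. This leaves the question of whether the monodromy map is surjective on the set of all equations that are singular only along $S$. We show that it is, and that a fixed finite-dimensional space of equations is enough.

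\begin{THEOREM}\label{th:scalar}
For every $n$ there is a constant $C_n$ with the following property. Any representation $\rho:\pi_1(X-S)\to\GL(n,\C)$ is the monodromy of an equation of order $n$ on $X-S$ that is Fuchsian along $R$ and whose level at $p$ is at most
\[C_n\,w^{3+\log_2w},\qquad w:=3g+r+2.\]
\end{THEOREM}

Nothing is assumed about $\rho$. The bound is independent of $\rho$, of the complex structure of $X$, and of the position of $S$.

The proof uses a family of equations with a large parameter $N$, whose solutions oscillate along a graph that carries the topology of $X-S$. As $N\to\infty$, the monodromy map of the family converges to an explicit map, which has a smooth point in every fiber.

\subsection{Opers}
For a connected reductive complex group $G$, the role of scalar equations is played by $G$-opers \cite{DS,BD}. We recall them in Section~\ref{sec:conventions}.

\begin{THEOREM}\label{th:opers}
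There is a constant $C_G$ such that any representation $\pi_1(X-S)\to G$ is the monodromy of a $G$-oper on $X-S$ that is Fuchsian along $R$ and has level at most $C_G\,w^{3+\log_2w}$ at $p$.
\end{THEOREM}

For $G=\PGL(2)$, this says that every representation is the holonomy of an unbranched meromorphic projective structure on the given Riemann surface $X-S$.

\subsection{The level at $p$}
The level must grow at least linearly in $g$ and $r$ when $n\ge2$. Indeed, suppose $\chi:=2g-2+r\ge0$. The equations that are Fuchsian along $R$ and have level at most $m$ at $p$ depend on at most
\[\sum_{i=1}^n h^0\bigl(K^i(iR+imp)\bigr)\le \frac{n(n+1)}2(\chi+m)+n\]
parameters. A basis of solutions adds $n^2$ more, while the representations form a manifold of dimension $(\chi+2)n^2$. Surjectivity thus forces
\[m\ge\frac{n-1}{n+1}(2g-2+r).\]

If $X=\PP^1$ and $S$ lies on a circle, our proof gives level at most $C_n(r+2)$, which has the right order of growth in $r$. We do not determine the optimal level in general.

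\subsection{Earlier work}
Bounds for the number of apparent singularities were given by M.~Ohtsuki \cite{Oh} and M.~Yoshida \cite{Yo}. For reductive $G$, D.~Arinkin \cite{Ar} showed that an irreducible meromorphic connection becomes an oper after finitely many further points are removed. The corresponding local statement is due to E.~Frenkel and X.~Zhu \cite{FZ}. Those two theorems preserve the meromorphic gauge class of the connection. We preserve its monodromy and the set $S$, and give up the gauge class at $p$.

In rank two, one can also gain parameters by varying the complex structure. This is the setting of the theorem of D.~Gallo, M.~Kapovich and A.~Marden \cite{GKM} and of the work on its meromorphic analogues, such as \cite{AB,FaG}.

On a fixed surface, Theorem~\ref{th:scalar} for $n=1$ follows from the Riemann--Roch theorem. For $n=2$ and trivial $\rho$, the existence of an equation follows from the construction by F.~Forstneri\v c and T.~Ohsawa \cite{FO} of a function of finite order without critical points. To our knowledge, the statement for arbitrary $\rho$ is new already for $n=2$.

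Several ingredients of the proof are borrowed. Section~\ref{sec:real} is a real variant of G.~Belyi's method of moving critical values \cite{Be}. Section~\ref{sec:fuchs} uses the normal form of B.~Kostant \cite{Ko} and of V.~Drinfeld and V.~Sokolov \cite{DS}. Section~\ref{sec:limit} is a WKB computation, and its outcome is of the same kind as the asymptotic formulas for monodromy in \cite{GMN}. Finally, passing from a smooth point of a degenerate member of a family to the nearby members is a standard device, which is applied to opers in \cite{Ar}.

\subsection{Organization}
In Section~\ref{sec:conventions}, we fix notation and state the result for simply connected groups (Theorem~\ref{th:sc}). In Section~\ref{sec:family}, we construct the family of opers and deduce Theorem~\ref{th:sc} from four propositions, which are proved in Sections~\ref{sec:real}--\ref{sec:words}. Theorems~\ref{th:scalar} and~\ref{th:opers} are derived in Section~\ref{sec:reductive}.

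\section{Conventions}\label{sec:conventions}

\subsection{The principal $\SL(2)$}\label{ss:sl2}
Until Section~\ref{sec:reductive}, $G$ is semisimple and simply connected, with Lie algebra $\frg$ and rank $\ell$. Norms are taken in a fixed faithful representation.

Let $\iota:\SL(2)\to G$ be a principal homomorphism. Let $e,h,f\in\frg$ be the images of $E_{12}$, $E_{11}-E_{22}$, $E_{21}$. The centralizer $\frg^e$ of $e$ has a basis $p_1,\dots,p_\ell$ with
\[[h,p_j]=2m_jp_j,\qquad m_j\in\mathbb Z_{\ge1},\]
and $\frg=\frg^e\oplus[f,\frg]$. Note that $e$ is a combination of those $p_j$ for which $m_j=1$.

Put $\Lambda=f-e$. This element is conjugate to $ih$ under $\iota(\SL(2))$, so its centralizer is a maximal torus $T$. Let $\frt$ be the Lie algebra of $T$. The function $\tau\mapsto\exp(\tau\Lambda)$ is $2\pi$-periodic, and we set
\[\bar p_j=\frac1{2\pi}\int_0^{2\pi}\Ad(\exp\tau\Lambda)p_j\,d\tau\in\frt.\]
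These elements form a basis of $\frt$. Indeed, $\frg$ is the direct sum of the $\SL(2)$-modules generated by the $p_j$. The $j$-th module is the space of binary forms of degree $2m_j$, with $p_j=x^{2m_j}$, and the average of this form over rotations is non-zero.

\subsection{Opers}
Fix a square root $K^{1/2}$. A \emph{projective connection} $q$ is an operator $K^{-1/2}\to K^{3/2}$ that has the form $\partial_x^2-q(x)$ in each coordinate $x$. In another coordinate $\tilde x$, its coefficient is
\begin{equation}\label{eq:schwarz}
\tilde q=q\cdot(dx/d\tilde x)^2-\tfrac12\{x,\tilde x\},
\end{equation}
where the braces denote the Schwarzian derivative. Every compact Riemann surface carries a holomorphic projective connection.

Consider the $G$-bundle induced by $\iota$ from the bundle of $1$-jets $(y',y)$ of sections of $K^{-1/2}$. A coordinate $x$, together with a square root of $dx$, trivializes this bundle. The transition functions have the form $(dx/d\tilde x)^{h/2}\exp(ce)$. Hence a projective connection $q$ and sections $\phi_j$ of $K^{m_j+1}$ define a connection on it, whose horizontal frames are the $G$-valued solutions of
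\begin{equation}\label{eq:oper}
\frac{dY}{dx}=\Bigl(f+q(x)e+\sum_j\phi_j(x)p_j\Bigr)Y.
\end{equation}
Such connections are $G$-opers in canonical form \cite[Section~3]{BD}.

We speak of an \emph{oper on $X-S$} if $q$ and the $\phi_j$ are holomorphic on $X-S$ and meromorphic on $X$. It has \emph{level at most $m$} at a point if the poles of $q$ and $\phi_j$ there have orders at most $2m$ and $(m_j+1)m$. As before, `Fuchsian' means level at most $1$.

\subsection{Main result}
A \emph{real structure function} is a pair $(u,\Sigma)$ in which
\begin{itemize}
\item $u$ is a non-constant meromorphic function on $X$ whose only pole is $p$;
\item $\Sigma\subset\R$ is a finite set with at least two elements that contains $u(R)$ and all finite critical values of $u$.
\end{itemize}

\begin{theorem}\label{th:sc}
There is a constant $C$, depending only on $G$, with the following property. If $(u,\Sigma)$ is a real structure function, then any $\rho:\pi_1(X-S)\to G$ is the monodromy of an oper on $X-S$ that is Fuchsian along $R$ and has level at most $C\,|\Sigma|\deg u$ at $p$.
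\end{theorem}

\section{A family of opers}\label{sec:family}

\subsection{Two preliminary statements}
The first statement provides the pair $(u,\Sigma)$.

\begin{proposition}\label{prop:real}
There is a real structure function with $\deg u\le w^{2+\log_2w}$ and $|\Sigma|\le3w$.
\end{proposition}

The second provides local models at the points of $R$. For functions $c=(c_1,\dots,c_\ell)$ holomorphic on the disk $|\xi|<2$, consider the equation
\begin{equation}\label{eq:fuchs}
\frac{dY}{d\xi}=\Bigl(f+\sum_j\xi^{-m_j-1}c_j(\xi)p_j\Bigr)Y.
\end{equation}

\begin{proposition}\label{prop:fuchs}
There is an integer $D\ge2$, depending only on $G$, such that for every $M\in G$ there are polynomials $b_1,\dots,b_\ell$ of degree less than $D$ with the following property. Whenever $c_j\equiv b_j\bmod\xi^D$ for all $j$, the equation \eqref{eq:fuchs} has a solution $\Phi[c]$ on the universal cover of the punctured disk such that
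\[\Phi[c](e^{2\pi i}\xi)=\Phi[c](\xi)\,M.\]
The solution depends continuously on $c$ for locally uniform convergence, and holomorphically on any holomorphic parameters of $c$.
\end{proposition}

\subsection{The graph}
Fix $(u,\Sigma)$ and put $L=2\dim G+1$. Choose $L$ points between each two consecutive points of $\Sigma$, and let $\Sigma'$ be the set of the chosen points. Let $\kappa$ be a real polynomial with
\[\kappa'(s)=\prod_{c\in\Sigma}(s-c)^{D-1}\prod_{c\in\Sigma'}(s-c).\]
Put
\[\theta=\kappa\circ u,\qquad \Gamma=u^{-1}\bigl([\min\Sigma,\max\Sigma]\bigr).\]

We call the points of $u^{-1}(\Sigma)$ \emph{nodes} and the points of $u^{-1}(\Sigma')$ \emph{mirrors}. Together they form the set $V$ of \emph{vertices}. The points of $R$ are nodes. The nodes cut $\Gamma$ into \emph{edges}, and the mirrors cut each edge into $L+1$ \emph{segments}. We orient all of them by increasing $u$.

The function $\theta$ is real on $\Gamma$, and it is a local coordinate at every interior point of a segment. At each vertex $v$, choose a coordinate $x_v$ such that
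\[\theta=\theta(v)+x_v^{k_v},\]
and a square root of $dx_v$. Thus $k_v=2$ at the mirrors and $k_v\ge D$ at the nodes. In this coordinate, the segments that end at $v$ lie on rays. At a mirror, $u$ is unramified, so there are two such rays and they are opposite.

Let $\Delta_v$ be the component at a node $v$ of the preimage of a small disk around $u(v)$. The space $\C-\Sigma$ retracts by deformation onto the part that lies in the interval and in these disks. Since $u$ is a covering over $\C-\Sigma$, we can lift the retraction. Therefore $X-S$ retracts by deformation onto $(\Gamma\cup\bigcup\Delta_v)-R$. Likewise, $X-p$ retracts onto $\Gamma$.

\begin{lemma}\label{lm:periods}
The forms in $\Omega:=H^0\bigl(K((2g+|V|)p)\bigr)$ have arbitrary integrals over the segments.
\end{lemma}
\begin{proof}
The claim is that $\Omega$ surjects onto $H^1(\Gamma,V;\C)=H^1(X-p,V;\C)$. This space is an extension of $H^1(X-p,\C)$ by a quotient of $\C^V$.

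For $g>0$, the space $H^0(K(2gp))$ has dimension $3g-1$, and its exact forms make up a subspace of dimension $g-1$. Hence it surjects onto $H^1(X-p,\C)$. The functions in $H^0(\mathcal O((2g-1+|V|)p))$ take arbitrary values on $V$, and their differentials account for the rest.
\end{proof}

\subsection{Marked local systems}
For every end of an edge at a node $v$, fix a lift to the universal cover of $\Delta_v-R$. A \emph{marking} of a $G$-local system on $X-S$ is a choice of a horizontal frame $\Phi_v$ on each of these covers. A marked local system has the following invariants:
\begin{itemize}
\item for $a\in R$, the monodromy $M_a\in G$ of $\Phi_a$ around $a$;
\item for an edge $E$ from $v$ to $v'$, the element $\gamma_E\in G$ such that the continuation of $\Phi_v$ along $E$ is $\Phi_{v'}\gamma_E$.
\end{itemize}
By the retraction above, these invariants determine the local system up to isomorphism.

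Fix $\rho$, and mark the corresponding local system in any way. From now on, $M_a$ and $\gamma_E$ denote its invariants. Let
\[b_{a,j}(\xi)=\sum_{l=0}^{D-1}b_{a,j,l}\,\xi^l\]
be the polynomials that Proposition~\ref{prop:fuchs} attaches to $M_a$. For a vertex $v\notin R$, put $b_{v,j}=0$.

\subsection{The family}
Choose a projective connection $q_0$ on $X-p$ with a pole of order at most $Dr+3$ at $p$ such that
\[q_0(x_a)=O(x_a^D)\qquad(a\in R).\]
This is possible because $H^1\bigl(K^2((Dr+3)p-DR)\bigr)=0$.

For $a\in R$ and $0\le l<D$, choose a meromorphic $1$-form $\mu_{a,j,l}$ that is holomorphic outside $\{a,p\}$, has at most a simple pole at $p$, and has polar part
\[k_a^{-m_j}x_a^{l-k_am_j-1}dx_a\]
at $a$. For real $N>0$, put
\[\mu_{N,j}=\sum_{a,l}b_{a,j,l}\,N^{l/k_a-m_j}\mu_{a,j,l}.\]
Since $l<D\le k_a$, the exponents satisfy
\begin{equation}\label{eq:exponent}
l/k_a-m_j\le-1/k_a.
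\end{equation}

For $\omega=(\omega_1,\dots,\omega_\ell)\in\Omega^\ell$, let $\nabla_{N,\omega}$ be the oper on $X-S$ given by
\begin{equation}\label{eq:family}
q=q_0-N^2d\theta^2,\qquad \phi_j=(N\,d\theta)^{m_j}(\omega_j+\mu_{N,j}).
\end{equation}
Its level at $p$ is at most
\[\max\bigl(\deg\theta+1,\;2g+|V|,\;Dr+3\bigr).\]
Here $\deg\theta\le(D+L)|\Sigma|\deg u$ and $r\le|V|\le(L+1)|\Sigma|\deg u$. Also, $2g$ is at most the number of edges, which is less than $|\Sigma|\deg u$. So the level obeys the bound of Theorem~\ref{th:sc}.

\subsection{The family near a vertex}\label{ss:inner}
Near a vertex $v$, write $k=k_v$ and use the coordinate
\[\xi=\xi_v=N^{1/k}x_v,\]
so that $N\,d\theta=d(\xi^k)$. The \emph{model equation} at $v$ is
\begin{equation}\label{eq:model}
\frac{dY}{d\xi}=\Bigl(f-k^2\xi^{2k-2}e+\sum_j\xi^{-m_j-1}b_{v,j}(\xi)p_j\Bigr)Y.
\end{equation}
It depends on neither $N$ nor $\omega$.

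The polar parts of the forms $\mu_{N,j}$ were chosen to produce exactly the last sum. Thus the matrix of $\nabla_{N,\omega}$ in the coordinate $\xi$ is the matrix of \eqref{eq:model} plus
\begin{equation}\label{eq:error}
N^{-2/k}q_0(x_v)\,e+N^{-1/k}\sum_j(k\xi^{k-1})^{m_j}\psi_{N,j}(x_v)\,p_j,
\end{equation}
where $\psi_{N,j}\,dx_v$ is the holomorphic part of $\omega_j+\mu_{N,j}$ at $v$. By \eqref{eq:exponent}, the functions $\psi_{N,j}$ stay bounded. Hence \eqref{eq:error} tends to zero as $N\to\infty$, locally uniformly in $\xi\in\C$ and in $\omega$.

If $v=a\in R$, the same formulas show that $\nabla_{N,\omega}$ has the form \eqref{eq:fuchs} with $c_j\equiv b_{a,j}\bmod\xi^D$. In particular, it is Fuchsian at $a$.

For large $N$, we mark $\nabla_{N,\omega}$ as follows. At $a\in R$, we take the frame $\Phi[c]$ of Proposition~\ref{prop:fuchs}. At any other node, we take the frame that equals $1$ at $\xi=0$. The monodromy of the frame at $a$ is then exactly $M_a$. Denote the edge invariants by $\gamma_E(N,\omega)$. They are holomorphic in $\omega$.

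\subsection{Plan of proof}
By Dirichlet's approximation theorem, there is a sequence $N\to\infty$ along which
\begin{equation}\label{eq:phases}
\exp(N\theta(v)\Lambda)\to1\qquad\text{for all }v\in V.
\end{equation}
All limits in $N$ are taken along this sequence. For a segment $\sigma$, put
\[t_\sigma(\omega)=\exp\Bigl(\sum_j\Bigl(\int_\sigma\omega_j\Bigr)\bar p_j\Bigr)\in T.\]
Call an element $s\in G$ \emph{mixing} if $\frt$ and $\Ad(s)\frt$ generate the Lie algebra $\frg$.

\begin{proposition}\label{prop:limit}
Let $E$ be an edge with consecutive segments $\sigma_0,\dots,\sigma_L$. There are elements $C_E,C'_E\in G$ and mixing elements $s_1,\dots,s_L$, all independent of $\omega$, such that
\[\gamma_E(N,\omega)\longrightarrow C'_E\,t_{\sigma_L}(\omega)\,s_L\cdots t_{\sigma_1}(\omega)\,s_1\,t_{\sigma_0}(\omega)\,C_E\]
locally uniformly in $\omega$.
\end{proposition}

\begin{proposition}\label{prop:words}
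If $s_1,\dots,s_L$ are mixing, then every fiber of the map
\[T^{L+1}\to G:(t_0,\dots,t_L)\mapsto t_Ls_L\cdots t_1s_1t_0\]
contains a point at which the map is a submersion.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:sc}]
Consider the holomorphic maps
\[F_N:\Omega^\ell\to\prod_EG:\omega\mapsto(\gamma_E(N,\omega))_E.\]
By Proposition~\ref{prop:limit}, they converge locally uniformly to a map $F$.

Since the $\bar p_j$ form a basis of $\frt$, Lemma~\ref{lm:periods} shows that $\omega\mapsto(t_\sigma(\omega))_\sigma$ is a surjective submersion onto $\prod_\sigma T$. Distinct edges have no segment in common. By Proposition~\ref{prop:words}, there is therefore a point $\omega^0$ at which $F$ is a submersion and $F(\omega^0)=(\gamma_E)_E$.

Restrict to a small ball in an affine subspace through $\omega^0$ on which $F$ is biholomorphic onto its image. By Rouch\'e's theorem, for large $N$ the map $F_N$ also takes the value $(\gamma_E)_E$ at some point $\omega$ of this ball. The marked local system of $\nabla_{N,\omega}$ then has the same invariants as that of $\rho$.
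\end{proof}

\section{Functions with real critical values}\label{sec:real}

\begin{proof}[Proof of Proposition~\ref{prop:real}]
Take a non-constant $u_0\in H^0(\mathcal O((g+1)p))$. Its differential has at most $3g$ zeros. Let $\Sigma_0\subset\C$ consist of $u_0(R)$ and the finite critical values of $u_0$, so that $|\Sigma_0|\le w-2$.

Suppose $(u_i,\Sigma_i)$ has been constructed. Let $\nu_i$ be the number of non-real conjugate pairs $\{z,\bar z\}$ that meet $\Sigma_i$. If $\nu_i>0$, choose a non-zero real linear combination $P_i$ of $z,\dots,z^{\nu_i+1}$ that is real on these pairs. It exists because this imposes $\nu_i$ real linear conditions. Put
\[u_{i+1}=P_i\circ u_i,\qquad\Sigma_{i+1}=P_i(\Sigma_i)\cup\{\text{finite critical values of }P_i\}.\]
The set $\Sigma_{i+1}$ contains $u_{i+1}(R)$ and the finite critical values of $u_{i+1}$.

The set $P_i(\Sigma_i)$ is real. The polynomial $P_i$ has at most $\nu_i$ critical points, and the non-real ones come in conjugate pairs. Hence
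\[\nu_{i+1}\le\nu_i/2,\qquad|\Sigma_{i+1}|\le|\Sigma_i|+\nu_i.\]
After at most $1+\log_2w$ steps, we reach a real set with at most $3(w-2)$ elements. Each step multiplies the degree by at most $w$, and $\deg u_0\le w$. If necessary, add two real points to the final set.
\end{proof}

\section{Fuchsian models}\label{sec:fuchs}

In this section, we prove Proposition~\ref{prop:fuchs}. The substitution $Y=\xi^{-h/2}Z$ turns \eqref{eq:fuchs} into
\begin{equation}\label{eq:log}
\xi\frac{dZ}{d\xi}=B(\xi)Z,\qquad B=f+\frac h2+\sum_jc_jp_j.
\end{equation}
It multiplies the monodromy by the central element $\iota(-1)$. So we need a solution $Z$ with monodromy $M':=\iota(-1)M$.

\subsection{A logarithmic connection with regular residue}
Fix a maximal torus and a Borel subgroup containing it. By the Jordan decomposition, we can write
\[M'=\gamma\exp(2\pi i\lambda)\exp(2\pi i\nu)\gamma^{-1}.\]
Here $\lambda$ lies in the Cartan subalgebra, and $\nu=\sum\nu_\alpha$ is a sum of root vectors for positive roots $\alpha$ with $\alpha(\lambda)\in\mathbb Z$.

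After adding a cocharacter to $\lambda$, we may assume that its real part lies in a fixed bounded subset of the open dominant chamber. Then $\lambda$ is regular, and the integers $\alpha(\lambda)$ above are positive.

The function $Z^1=\xi^\lambda\xi^\nu\gamma^{-1}$ has monodromy $M'$. It satisfies $\xi\,dZ^1/d\xi=B^1Z^1$ for the polynomial
\[B^1=\lambda+\sum_\alpha\xi^{\alpha(\lambda)}\nu_\alpha.\]
There is an integer $d\ge1$, depending only on $G$, such that
\begin{equation}\label{eq:growth}
\|Z^1\|,\ \|(Z^1)^{-1}\|=O(|\xi|^{-d})
\end{equation}
as $\xi\to0$ with bounded argument. Put $D=2d+1$.

\subsection{Normal form}
By Kostant's theorem \cite{Ko}, the slice $f+\frg^e$ meets every regular adjoint orbit. So does its conjugate
\[\Ad(\exp(e/2))(f+\frg^e)=f+h/2+\frg^e.\]
After a constant gauge transformation, the residue $B_0$ of our connection therefore lies in $f+h/2+\frg^e$.

The gauge transformation by $\exp(\xi^kA)$, where $k\ge1$ and $A\in\frg$, preserves the coefficients of the powers below $\xi^k$. It adds $kA-[B_0,A]$ to the coefficient of $\xi^k$. We claim that
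\[\frg=\frg^e+(k-\ad B_0)\frg.\]
Indeed, grade $\frg$ by the eigenvalues of $\ad(h/2)$. The operator $k-\ad B_0$ is $-\ad f$, which has degree $-1$, plus terms of non-negative degree. The claim follows from $\frg=\frg^e\oplus[f,\frg]$ by eliminating the lowest component repeatedly.

Applying this for $k=1,\dots,D-1$, we obtain an entire $\frg$-valued function
\[B^0\equiv f+\frac h2+\sum_jb_jp_j\mod\xi^D,\]
with polynomials $b_j$ of degree less than $D$. The equation $\xi\,dZ/d\xi=B^0Z$ has a solution $Z^0$ that differs from $Z^1$ by an entire $G$-valued left factor. In particular, $Z^0$ has monodromy $M'$ and satisfies \eqref{eq:growth}.

\subsection{Perturbation}
Now let $B$ be as in \eqref{eq:log} with $c_j\equiv b_j\bmod\xi^D$. Put $Z=Z^0U$. The equation for $U$ is
\[\frac{dU}{d\xi}=\xi^{-1}(Z^0)^{-1}(B-B^0)Z^0\,U.\]
Its coefficient is $\frg$-valued. By \eqref{eq:growth}, it is bounded near $0$ in every sector of bounded opening. Hence there is a unique solution $U$ that tends to $1$ at $0$ in all such sectors. This solution is $G$-valued. It is given by the Picard series, so it has the required dependence on $c$.

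If $M''$ is the monodromy of $Z$, then $M'U(e^{2\pi i}\xi)=U(\xi)M''$. Letting $\xi\to0$ gives $M''=M'$. We take $\Phi[c]=\xi^{-h/2}Z$. \qed

\section{The limit of the monodromy map}\label{sec:limit}

In this section, we prove Proposition~\ref{prop:limit}. All estimates are uniform for $\omega$ in a bounded set.

\subsection{Normalized solutions of the model}
On each segment $\sigma$, fix a square root of $d\theta$, and trivialize the bundle by means of the coordinate $N\theta$. Near an endpoint $v$, this coordinate differs by a constant from
\[\tau=\xi_v^{k},\qquad k=k_v,\]
which is real on $\sigma$. The transition between the trivializations given by $\xi_v$ and by $\tau$ is a function of $\xi_v$ that does not depend on $N$.

Pass to the coordinate $\tau$ in \eqref{eq:model}. By \eqref{eq:schwarz}, the term $-k^2\xi^{2k-2}e$ becomes $(-1+O(\tau^{-2}))e$. The coefficient of $p_j$ in the last sum becomes
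\[k^{-m_j-1}\tau^{-m_j-1}b_{v,j}(\xi).\]
Since $b_{v,j}$ is zero or has degree less than $k$, the model takes the form
\[\frac{dY}{d\tau}=\bigl(\Lambda+O(|\tau|^{-1-1/k})\bigr)Y\]
along the ray of $\sigma$. The error is integrable at infinity, and $\exp(\tau\Lambda)$ is bounded for real $\tau$. Thus there is a unique solution $J_{v,\sigma}$ on the ray such that, in this trivialization,
\begin{equation}\label{eq:jost}
\exp(-\tau\Lambda)J_{v,\sigma}\to1\qquad(|\tau|\to\infty).
\end{equation}

\subsection{Passing along a segment}
\begin{lemma}\label{lm:segment}
Let $\sigma$ go from $v$ to $v'$, and let $Y_N$ be horizontal frames of $\nabla_{N,\omega}$ along $\sigma$. If $Y_N$ converges to $J_{v,\sigma}\gamma$ in the coordinate $\xi_v$, then it converges to $J_{v',\sigma}\,t_\sigma(\omega)\gamma$ in the coordinate $\xi_{v'}$.
\end{lemma}
\begin{proof}
Put $U_N=\exp(-N\theta\Lambda)Y_N$, where $Y_N$ is written in the trivialization given by $N\theta$. By \eqref{eq:family},
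\[dU_N=(\alpha_N+\epsilon_N)U_N,\]
where
\begin{align*}
\alpha_N&=\Ad(\exp(-N\theta\Lambda))\sum_j\omega_jp_j,\\
\epsilon_N&=\Ad(\exp(-N\theta\Lambda))\Bigl(N^{-1}\tilde q_0(\theta)\,d\theta\;e+\sum_j\mu_{N,j}p_j\Bigr).
\end{align*}
Here $\tilde q_0$ is the coefficient of $q_0$ in the coordinate $\theta$.

\emph{Step 1: the equation $dU=\alpha_NU$.}
The forms $\alpha_N$ are bounded in $L^1(\sigma)$, so the transport of this equation is bounded. Put $\bar\alpha=\sum\omega_j\bar p_j$. Then $\alpha_N-\bar\alpha$ is a finite sum of fixed integrable forms multiplied by $e^{inN\theta}$ with integers $n\ne0$. By the Riemann--Lebesgue lemma, its primitive $W_N$ vanishing at $v$ tends to zero uniformly on $\sigma$.

For a solution $U$, we have
\[d\bigl((1-W_N)U\bigr)=\bar\alpha\,(1-W_N)U+(\bar\alpha W_N-W_N\alpha_N)U,\]
and the last term tends to zero in $L^1$. By Gronwall's inequality, the transport along $\sigma$ converges to that of $dU=\bar\alpha U$. The latter is $t_\sigma(\omega)$, because $\frt$ is commutative.

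\emph{Step 2: the error term.}
Fix $A>1$, and put $k=\max(k_v,k_{v'})$. Let $\sigma_{N,A}\subset\sigma$ be the part where
\[N|\theta-\theta(v)|\ge A\quad\text{and}\quad N|\theta-\theta(v')|\ge A.\]
By \eqref{eq:schwarz}, $\tilde q_0=O(|\theta-\theta(v)|^{-2})$ near $v$, and similarly near $v'$. So the first term of $\epsilon_N$ has $L^1$ norm $O(A^{-1})$ on $\sigma_{N,A}$.

If an endpoint $a$ of $\sigma$ lies in $R$, each term of the polar part of $\mu_{N,j}$ at $a$ contributes at most a constant times
\[N^{l/k_a-m_j}\int_{(A/N)^{1/k_a}}^\infty x^{l-k_am_j-1}dx=O(A^{l/k_a-m_j}).\]
The rest of $\mu_{N,j}$ tends to zero in $L^1(\sigma)$. Using \eqref{eq:exponent}, we get
\[\limsup_N\int_{\sigma_{N,A}}\|\epsilon_N\|=O(A^{-1/k}).\]
Also, the integral of $\|\alpha_N\|$ over $\sigma-\sigma_{N,A}$ tends to zero. By Step~1 and Gronwall's inequality, the transport $P_{N,A}$ of $U_N$ along $\sigma_{N,A}$ satisfies
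\begin{equation}\label{eq:outer}
\limsup_N\|P_{N,A}-t_\sigma(\omega)\|=O(A^{-1/k}).
\end{equation}

\emph{Step 3: matching.}
Let $Y'_N$ be the horizontal frame that agrees with $J_{v',\sigma}$ at the point $|\xi_{v'}|=1$ of $\sigma$. By Section~\ref{ss:inner}, it converges to $J_{v',\sigma}$ in the coordinate $\xi_{v'}$. Write $Y_N=Y'_N\gamma_N$ with $\gamma_N\in G$.

Let $N\to\infty$ and then $A\to\infty$. By \eqref{eq:phases} and \eqref{eq:jost}, the value of $U_N$ at the initial point of $\sigma_{N,A}$ tends to $\gamma$. For the same reason, the value of $\exp(-N\theta\Lambda)Y'_N$ at its final point tends to $1$. Since $\gamma_N$ does not depend on $A$, the estimate \eqref{eq:outer} gives $\gamma_N\to t_\sigma(\omega)\gamma$.
\end{proof}

\subsection{Passing through a mirror}
Let $v$ be a mirror with incoming segment $\sigma$ and outgoing segment $\sigma'$. The solutions of the model at $v$ are entire, so
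\[J_{v,\sigma}=J_{v,\sigma'}\,s_v\]
for some $s_v\in G$.

\begin{lemma}\label{lm:mirror}
The element $s_v$ is mixing.
\end{lemma}
\begin{proof}
The model at $v$ is induced by $\iota$ from the equation
\[y''+4\xi^2y=0.\]
Hence $s_v=\iota(s)$, where $s$ is defined in the same way for $\SL(2)$. The equation is invariant under $\xi\mapsto i\xi$, so we may assume that the two rays are the real half-axes.

Call a solution \emph{pure} on a ray if it is asymptotic there to a non-zero multiple of $|\xi|^{-1/2}e^{\pm i\xi^2}$. By \eqref{eq:jost}, the solutions that are pure on the ray of $\sigma$ are obtained by applying $J_{v,\sigma}$ to the eigenvectors of $\Lambda$. The same holds for $\sigma'$.

The equation has an even solution $y_0$ and an odd solution $y_1$. For $\xi>0$, they are $\sqrt\xi$ times the Bessel functions of orders $-1/4$ and $1/4$ evaluated at $\xi^2$. Up to a common constant factor,
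\[y_0=\xi^{-1/2}\bigl(\cos(\xi^2-\tfrac\pi8)+o(1)\bigr),\qquad
y_1=\xi^{-1/2}\bigl(\cos(\xi^2-\tfrac{3\pi}8)+o(1)\bigr)\]
as $\xi\to+\infty$. So the pure solutions on the positive ray are the multiples of $y_0-e^{\pm\pi i/4}y_1$. On the negative ray, they are the multiples of $y_0+e^{\pm\pi i/4}y_1$.

These four lines are distinct. Therefore $\Lambda$ and $s\Lambda s^{-1}$ have no common eigenvector. Every proper subalgebra of $\mathfrak{sl}(2)$ is solvable, so the two elements generate $\mathfrak{sl}(2)$.

It follows that the subalgebra generated by $\frt$ and $\Ad(s_v)\frt$ contains $e,h,f$. It is then stable under $\iota(\SL(2))$. Along with $\frt$, it thus contains the Cartan subalgebra that centralizes $h$. Hence it contains the root components of $e$ and $f$. These are the root vectors of the simple roots and of their negatives, and they generate $\frg$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:limit}}
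Let $E$ go from $v$ to $v'$. By Section~\ref{ss:inner} and Proposition~\ref{prop:fuchs}, the frames that mark $\nabla_{N,\omega}$ at $v$ and $v'$ converge to solutions $\Phi^\infty_v$ and $\Phi^\infty_{v'}$ of the models. These solutions do not depend on $\omega$. Define $C_E$ and $C'_E$ by
\[\Phi^\infty_v=J_{v,\sigma_0}C_E,\qquad J_{v',\sigma_L}=\Phi^\infty_{v'}C'_E\]
on the chosen lifts of the two rays. Let $s_i$ be the element attached to the $i$-th mirror of $E$. It is mixing by Lemma~\ref{lm:mirror}.

Continue the frame at $v$ along $E$. At a mirror, convergence on one ray implies convergence on the whole $\xi$-plane, because the equations converge there. Applying Lemma~\ref{lm:segment} to each segment in turn, we find that near $v'$ the continued frame converges to
\[\Phi^\infty_{v'}\,C'_E\,t_{\sigma_L}(\omega)\,s_L\cdots s_1\,t_{\sigma_0}(\omega)\,C_E.\]
This is the assertion. \qed

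\section{Products of tori}\label{sec:words}

\begin{proof}[Proof of Proposition~\ref{prop:words}]
Let $Z_l$ be the Zariski closure of $Ts_lT\cdots s_1T$. It is irreducible and stable under left multiplication by $T$, and $s_{l+1}Z_l\subset Z_{l+1}$.

Suppose $\dim Z_{l+1}=\dim Z_l$. Then $Z_{l+1}=s_{l+1}Z_l$ is stable under both $T$ and $s_{l+1}Ts_{l+1}^{-1}$. Since $s_{l+1}$ is mixing, this forces $Z_{l+1}=G$. Hence $Z_d=G$ for $d=\dim G$.

Recall that $L=2d+1$, and split the product as
\[(t_Ls_L\cdots s_{d+2}t_{d+1})\;s_{d+1}\;(t_ds_d\cdots s_1t_0).\]
By the argument above, each bracket defines a dominant map $T^{d+1}\to G$. By generic smoothness, the values that the two maps take at submersive points fill dense Zariski open sets $O_1,O_2\subset G$.

For any $\gamma\in G$, the sets $O_1^{-1}\gamma$ and $s_{d+1}O_2$ meet. Thus $\gamma\in O_1s_{d+1}O_2$, which gives a preimage of $\gamma$ at which the whole map is a submersion.
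\end{proof}

This completes the proof of Theorem~\ref{th:sc}.

\section{Reductive groups and scalar equations}\label{sec:reductive}

We use two facts. First, $\pi_1(X-S)$ is free, so its representations lift along surjective homomorphisms. Second, the forms in
\[H^0\bigl(K(R+(2g+1)p)\bigr)\]
have arbitrary periods on $X-S$. Indeed, forms with simple poles along $S$ have arbitrary residues along $R$, and $H^0(K(2gp))$ surjects onto $H^1(X-p,\C)$.

\subsection{Reductive groups}
Let $G$ be connected reductive. Let $Z$ be its connected center, and let $G'$ be the simply connected cover of its derived group. A $G'$-oper and a connection $d-\alpha$ on the trivial $Z$-bundle induce a $G$-oper. We say that it has level at most $m$ at a point if the $G'$-oper does and $\alpha$ has a pole of order at most $m$ there.

\begin{proof}[Proof of Theorem~\ref{th:opers}]
Lift the representation to $Z\times G'$. Realize its first component by a form $\alpha$ with poles bounded by $R+(2g+1)p$. Realize the second component by Theorem~\ref{th:sc}, applied to the pair $(u,\Sigma)$ of Proposition~\ref{prop:real}.
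\end{proof}

\subsection{Scalar equations}
\begin{proof}[Proof of Theorem~\ref{th:scalar}]
Write $\rho=\rho_1\otimes\rho'$, where $\rho_1$ is a character and $\rho'$ takes values in $\SL(n)$. Realize $\rho'$ by an oper \eqref{eq:oper}, using Theorem~\ref{th:sc} and Proposition~\ref{prop:real}.

In a basis of weight vectors for $h$, the matrix of \eqref{eq:oper} has non-zero constants just below the diagonal and zeros further down. The last coordinate $y$ of a horizontal vector is a section of $\mathcal L=K^{(1-n)/2}$, and it determines the other coordinates. It satisfies a monic equation of order $n$, whose monodromy is $\rho'$.

The coefficient $a_i$ of this equation is a differential polynomial of weight $i$ in $q$ and the $\phi_j$, where $q$, $\phi_j$ and $\partial_x$ have weights $2$, $m_j+1$ and $1$. Hence the equation has no singular points outside $S$, and it obeys the same bounds on the level as the oper.

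Since $H^1(K(p))=0$, the bundle $\mathcal L^{-1}$ has a connection whose only singularity is a simple pole at $p$. After adding a form with poles bounded by $R+(2g+1)p$, we may assume that its monodromy is $\rho_1$. Let $\psi$ be a non-zero multivalued horizontal section. It has no zeros on $X-S$.

The products $\psi y$ are multivalued functions with monodromy $\rho$. They are the solutions of the equation obtained by replacing $\partial_x$ with $\partial_x-\psi'/\psi$. The function $\psi'/\psi$ has at most simple poles along $R$ and a pole of order at most $2g+1$ at $p$. So the new equation is Fuchsian along $R$ and has the required level at $p$.
\end{proof}

If $X=\PP^1$ and $S$ lies on a circle, we can take $u$ to be a M\"obius transformation and $|\Sigma|=\max(r,2)$. Theorem~\ref{th:sc} then gives the linear bound stated in the introduction.

\end{document}
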